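\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Backward uniqueness with Type I singularities]{Backward uniqueness theorems for mean curvature flow with Type I singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two Type I mean curvature flows of closed connected embedded surfaces in $\R^3$ coincide as soon as their slices at the singular time meet in a set of positive area. Nothing is assumed about the tangent flows or the singular set. This proves the backward uniqueness conjecture of Daniels-Holgate and Hershkovits for flows with finitely many singular times, all of Type I. In higher dimensions we treat all Type I flows with cylindrical and asymptotically conical singularities. The proof continues the flows around the singular time through complex times, where a forward energy argument of Lee and Ma applies.
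\end{abstract}

\maketitle

\section{Introduction}
A closed hypersurface of $\R^{n+1}$ moving by mean curvature flow (MCF) becomes singular in finite time. The backward uniqueness problem asks whether a later slice of the flow determines the earlier ones.

As long as the flow is smooth, the answer is yes. Following Kotschwar's work on Ricci flow \cite{K1}, this was shown by Huang \cite{Huang} for hypersurfaces, by Zhang \cite{Zhang} in higher codimension, and by Lee and Ma \cite{LM} in curved ambient spaces.

Much less is known at a singular time. Wang proved that a self-shrinker with a conical end is determined by its cone \cite{W1}, and obtained a result for cylindrical ends under infinite order decay \cite{W2}. The first theorem for closed flows is due to Daniels-Holgate and Hershkovits \cite{DH}: two flows with only asymptotically conical singularities and the same singular slice are equal. They conjecture that the outermost flows of two closed connected surfaces in $\R^3$ which agree at one time before extinction agree at all earlier times \cite[Conjecture 1]{DH}.

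Two kinds of non-compact singularity models in $\R^3$ are left open in \cite{DH}. One is the cylinder, for which further work is announced there. The other consists of non-cylindrical shrinkers with a cylindrical end, whose existence is the subject of Ilmanen's no cylinder conjecture. We also mention that Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} prove a linear backward uniqueness theorem for the conjugate linearized equation after a nondegenerate cylindrical singularity.

Our first result covers all singularity models in $\R^3$ at once. A MCF $M_t$, $t\in[0,T)$, is of \emph{Type I} if its second fundamental form satisfies
\begin{equation}\label{typeI}
|A|^2\le \frac{L}{T-t}
\end{equation}
for some $L>0$. In this case $M_t$ converges to a compact set $M_T$ as $t\to T$.

\begin{thm}\label{thm surfaces}
Let $M_t,\widetilde M_t$, $t\in[0,T)$, be Type I MCFs of closed connected embedded surfaces in $\R^3$. If $\mathcal H^2(M_T\cap\widetilde M_T)>0$, then $M_t=\widetilde M_t$ for all $t$.
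\end{thm}

The area condition cannot be replaced by $M_T=\widetilde M_T$, since different convex surfaces may shrink to the same point at the same time. In higher dimensions we prove the following; the terminology is recalled in section 2.

\begin{thm}\label{thm hypersurfaces}
Let $M_t,\widetilde M_t$, $t\in[0,T)$, be Type I MCFs of closed connected embedded hypersurfaces in $\R^{n+1}$, $n\ge2$. Suppose that each singular point of either flow at time $T$ is cylindrical or asymptotically conical. If $\mathcal H^n(M_T\cap\widetilde M_T)>0$, then $M_t=\widetilde M_t$ for all $t$.
\end{thm}

The bound (\ref{typeI}) is automatic near an asymptotically conical singularity (see \cite{CS}), so theorem \ref{thm hypersurfaces} extends the main theorem of \cite{DH}. The cylindrical singularities may be degenerate and need not be isolated. By \cite{Wh2}, all embedded mean convex flows of Type I are included.

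In contrast with \cite{DH}, only a piece of the final slice has to be known. This matters for the conjecture, because a component which pinches off may vanish before the two flows are compared.

\begin{thm}\label{thm weak}
Let $M_t,\widetilde M_t$ be the time slices of the spacetime supports of two integral Brakke flows starting from closed connected embedded surfaces in $\R^3$. Suppose that, apart from finitely many times in $(0,T]$, both are smooth flows of closed embedded surfaces on $[0,T]$, and that each exceptional time is approached from below at the Type I rate. If $\mathcal H^2(M_T\cap\widetilde M_T)>0$, then $M_0=\widetilde M_0$.
\end{thm}

Thus the conjecture holds for flows with finitely many singular times, all of Type I. Flows from generic surfaces are of this kind, by \cite{DHS} and \cite[Theorem 1.9]{SX}. We do not treat Type II singularities, so the conjecture in full generality is not proved here.

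The proofs in \cite{W1,W2,DH} rest on Carleman estimates. We use instead the argument by which Lee and Ma \cite{LM} prove \emph{forward} uniqueness, building on the energy method of Kotschwar \cite{K2}. Without fixing a gauge, they compare two flows through an integral $E$ of the differences of $dF$, $\Gamma$ and $A$. Under a scale invariant curvature bound, $E'\le CE/t$ up to a cutoff error. The factor $1/t$ is overcome because $E$ vanishes to infinite order, and the error is controlled by raising the cutoff function to a high power.

To apply this to a backward problem, we show that near a regular point of $M_T$ each flow extends holomorphically in $t$ to the sector
\begin{equation}\label{sector}
\cS_r=\{t\in\C:\ 0<|T-t|<r,\ |\arg(T-t)|<2\pi/3\}.
\end{equation}
This sector contains rays which leave $T$ in a forward parabolic direction. Along such a ray the energy argument shows that the two flows differ by $O(e^{-c/|T-t|})$. Since the opening of $\cS_r$ exceeds $\pi$, the difference must vanish identically. In particular, the two flows are never compared near their singularities.

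The main technical work is the extension to $\cS_r$. A shrinking cylinder extends explicitly, and the equation along it stays parabolic on suitable logarithmic spirals around $T$. For a general shrinker we keep a large compact part real, after rescaling, and turn the ends slowly into the complex domain. This is modelled on complex scaling in spectral theory \cite{AC}. Continuation around a blow-up time goes back to Masuda's work on $u_t=\Delta u+u^2$ \cite{Masuda}; see also \cite{Stuke}. For smooth flows, the link between time analyticity and backward uniqueness is well known; see for example \cite{K3}. We obtain analyticity by the parameter trick of Angenent \cite{Ang}, localized as in \cite{EPS}.

Section 2 contains the notations and the cylindrical models. In section 3 we solve the flow in complex time near an approximate solution, and in section 4 we apply this to shrinkers. The extension to $\cS_r$ and the energy estimate are in section 5. We prove theorem \ref{thm surfaces} and theorem \ref{thm hypersurfaces} in section 6, and theorem \ref{thm weak} in section 7.

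\section{Preliminaries and notations}
Until the end of section 5 the codimension is arbitrary and the flows need only be immersed. Let $\Sigma$ be a connected $n$-manifold and let $F:\Sigma\times[0,T)\to\R^N$ solve $\partial_tF=H$. We write $g$ for the induced metric and $\Gamma$ for its Christoffel symbols, and regard $A=\nabla dF$ as an $\R^N$-valued tensor. Then (see \cite[Section 2]{LM})
\begin{equation}\label{evolution}
\begin{split}
\partial_t dF&=\nabla H,\qquad \partial_t\Gamma=A*\nabla A,\\
\partial_tA&=\Delta A+A*A*A+A*\nabla A*dF,
\end{split}
\end{equation}
where $*$ denotes contractions using $g^{-1}$ and the Euclidean product. By Chen and Yin \cite{CY}, two complete MCFs with bounded second fundamental forms and the same initial immersion are equal.

Suppose that $\Sigma$ is closed and (\ref{typeI}) holds. Then $F(\cdot,t)$ converges uniformly to a map $F(\cdot,T)$, and $|\nabla^kA|^2\le C_k(T-t)^{-k-1}$ \cite{Huisken}. We call $x_0\in\Sigma$ \emph{regular} if, near $x_0$, $F$ is a smooth family of immersions up to and including time $T$. Given $\tau_j\to0^+$, put
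$$F_j=\tau_j^{-1/2}F(\cdot,T-\tau_j),$$
and let $h_j$ and $d_j$ be the induced metric and distance. For any points $x_j$, a subsequence of $F_j-F_j(x_j)$ converges smoothly, in the pointed sense, to a complete connected immersion. We call it a \emph{limit of} $(F_j,x_j)$.

A \emph{cylinder} is an $n$-plane, or a submanifold congruent to $S^k(r)\times\R^{n-k}$ with $1\le k\le n$ and $r^2\ge2k$. A \emph{shrinker} is a connected proper immersion $X$ with $H=-X^\perp/2$ and with each $|\nabla^kA|$ bounded. It is \emph{cylindrical at infinity} if every limit of $(X,x_j)$ with $x_j\to\infty$ is a cylinder. Since planes count as cylinders, conical ends are allowed.

\begin{dfn}\label{admissible}
A closed Type I flow is \emph{admissible} if every sequence $\tau_j\to0^+$ has a subsequence along which there are points $p_j^1,\dots,p_j^\ell\in\Sigma$, with $\ell\ge0$ independent of $j$, such that
\begin{enumerate}
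\item each $(F_j,p_j^a)$ converges to a translate of a shrinker $X^a$;
\item if $d_j(x_j,p_j^a)\to\infty$ for all $a$ along a further subsequence, then every limit of $(F_j,x_j)$ along it is a cylinder.
\end{enumerate}
\end{dfn}

Passing to a subsequence and discarding some of the points, we may assume that no $X^a$ is a plane and that $d_j(p_j^a,p_j^b)\to\infty$ for $a\ne b$. Then (2) and a diagonal argument show that each $X^a$ is cylindrical at infinity.

For a flow of embedded hypersurfaces, a point $y\in M_T$ is \emph{regular} if its Gaussian density is one. By \cite{Wh3}, the flow is then a single graph near $y$, smooth up to time $T$, so $y$ is the image of a regular point of $\Sigma$. A singular point is \emph{cylindrical} if it has a multiplicity one shrinking $S^k\times\R^{n-k}$, $1\le k\le n$, as a tangent flow. It is \emph{asymptotically conical} if its tangent flows are smooth multiplicity one flows $\sqrt{-t}X$ which, away from the origin, converge smoothly with multiplicity one to a cone as $t\to0$.

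Next we allow complex values. For $U:\Sigma\to\C^N$ set $g_{kl}(U)=\partial_kU\cdot\partial_lU$, using the complex \emph{bilinear} product. Where $g(U)$ is invertible, $\Gamma(U)$, $A(U)$ and $H(U)$ are defined by the usual formulas. The \emph{rescaled flow} is
\begin{equation}\label{rescaled}
\partial_\theta U=\cR(U):=H(U)+\tfrac12U.
\end{equation}
If $F$ is a MCF and $\tau>0$, then $e^{\theta/2}\tau^{-1/2}F(\cdot,T-\tau e^{-\theta})$ solves (\ref{rescaled}). We will solve (\ref{rescaled}) along the segments $\theta=sz$, $s\in[0,1]$, with $z$ in the triangle
$$\Omega=\{a+\ii b:\ 0<a<1,\ |b|<3\pi a/4\}.$$
Note that $|z|<3$ on $\overline\Omega$.

\begin{lem}\label{angle}
For $z\in\overline\Omega$ and $\lambda,\mu\in[0,1]$, we have
$$\re\big[\bar z\,(\mu+(1-\mu)e^{\lambda z})\big]\ge|z|/3.$$
\end{lem}

\begin{proof}
It suffices to treat $\mu=0$ and $z=a+\ii b\ne0$ with $b\ge0$. Let $\gamma=\arg z\le\gamma_0:=\arctan(3\pi/4)$. As $b\le\tan\gamma$, we have $-\gamma_0\le\lambda b-\gamma\le3\pi/4-\gamma_0$. Both $\gamma_0$ and $3\pi/4-\gamma_0$ are less than $6/5$, and $\cos(6/5)>1/3$.
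\end{proof}

For a real immersion $X$, write $\mu=2|A|^2$ and define
\begin{equation}\label{model}
\cC_X(\sigma)=e^{\sigma/2}\left(X+\frac{2(1-e^{-\sigma})}{1+\sqrt{1-\mu+\mu e^{-\sigma}}}\,H\right),
\end{equation}
with the principal square root. There is $\epsilon_0>0$ such that this is holomorphic in $\sigma$ on a fixed neighbourhood of $\overline\Omega$ wherever $\mu\le1+\epsilon_0$. Clearly $\cC_X(0)=X$, and $\cC_{X+y}=\cC_X+e^{\sigma/2}y$ for $y\in\R^N$.

\begin{lem}\label{cylinder}
If $X$ is a cylinder, then $\cC_X$ solves (\ref{rescaled}), $\Gamma(\cC_X(\sigma))=\Gamma(X)$, and
$$\re\big[\bar z\,g(\cC_X(\lambda z))\big]\ge\tfrac13|z|\,g(X),\qquad z\in\overline\Omega,\ \lambda\in[0,1].$$
\end{lem}

\begin{proof}
For a plane, $\cC_X=e^{\sigma/2}X$. If $X=(x',x'')\in S^k(r)\times\R^{n-k}$, then $\mu=2k/r^2\le1$ and $H=(-\mu x'/2,0)$. Hence
$$\cC_X(\sigma)=e^{\sigma/2}\big(\sqrt{1-\mu+\mu e^{-\sigma}}\,x',\ x''\big),$$
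which is the rescaled shrinking cylinder. The metrics of the two factors are multiplied by the constants $\mu+(1-\mu)e^\sigma$ and $e^\sigma$. Now use lemma \ref{angle}.
\end{proof}

\begin{rem}
We use the following conventions. The letter $D$ denotes a nonempty convex open set, symmetric about the real axis, with $\overline D\subset\Omega$, and $\widehat D=\{\lambda z:\lambda\in[0,1],\ z\in\overline D\}$. A holomorphic extension in time is always smooth in all variables. Its domain is a union of convex open sets symmetric about the real axis, so two extensions of the same real flow agree on overlaps.

A sequence of tensors depending on $(x,s,z)$ is \emph{bounded} if, for $j\ge j_0$, each of its derivatives in $(x,s)$, of order zero or more, is bounded uniformly in $j,x,s,z$. It is $o(1)$ if in addition each of these derivatives tends uniformly to zero as $j\to\infty$. The positive constants $c,C$ may vary between occurrences.
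\end{rem}

\section{Solving the flow in complex time: Basic estimates}
In this section we show that a flow extends to complex times whenever there is a good approximate extension. A complete manifold has \emph{bounded geometry} if its injectivity radius has a positive lower bound and its curvature tensor is bounded together with each covariant derivative. Let $\|\cdot\|_{\alpha}$ and $\|\cdot\|_{2+\alpha}$ be the parabolic H\"older norms on $\Sigma\times[0,1]$, with $\alpha=1/2$.

\begin{lem}\label{perturbation}
Let $(\Sigma,h)$ have bounded geometry and let $\mathcal O\subset\C^d$ be open. For $\zeta\in\mathcal O$ and $w:\Sigma\times[0,1]\to\C^N$, consider
$$\partial_sw=a^{kl}(x,s,\zeta,\nabla w)\nabla_k\nabla_lw+b(x,s,\zeta,w,\nabla w),\qquad w(\cdot,0)=0.$$
Assume that, for $|w|+|\nabla w|<c$, the coefficients are holomorphic in $(\zeta,w,\nabla w)$ and bounded together with each derivative in $(x,s,w,\nabla w)$, and that $a$ is symmetric with $\re a\ge c\,h^{-1}$. There are $\epsilon_1,r_1,C>0$, depending only on these bounds, such that if
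$$\epsilon:=\sup_\zeta\|b(\cdot,\cdot,\zeta,0,0)\|_\alpha\le\epsilon_1,$$
then there is a unique solution with $\|w\|_{2+\alpha}\le r_1$. It is holomorphic in $\zeta$ and satisfies $\|w\|_{2+\alpha}\le C\epsilon$. Each higher derivative in $(x,s)$ is bounded in terms of the same data.
\end{lem}

\begin{proof}
Let $\mathcal L_\zeta$ be the linear operator obtained by evaluating $a$ at $\nabla w=0$ and replacing $b$ by its linear part at $(w,\nabla w)=0$. As a real system it is uniformly strongly parabolic. By the Schauder theory for parabolic systems \cite{Sol,Amann}, it is an isomorphism from the $C^{2+\alpha}$ functions vanishing at $s=0$ onto $C^\alpha$, and its inverse is bounded in terms of the data. The equation reads
$$w=\mathcal L_\zeta^{-1}\big(b(\cdot,\cdot,\zeta,0,0)+N_\zeta(w)\big),$$
where $N_\zeta(0)=0$ and
$$\|N_\zeta(w)-N_\zeta(w')\|_\alpha\le C(\|w\|_{2+\alpha}+\|w'\|_{2+\alpha})\|w-w'\|_{2+\alpha}.$$
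If $r_1$ and then $\epsilon_1$ are small, the right hand side is a contraction of the ball of radius $r_1$, with constant $1/2$. The iterates starting from $0$ are holomorphic in $\zeta$ and converge uniformly. The higher derivative bounds follow by the usual Schauder bootstrap.
\end{proof}

Now let $(\Sigma_j,h_j)$ have uniformly bounded geometry, and fix $D$ and $\omega\in(0,1]$. Suppose we are given maps $Y_j(x,s,z)$ and $X_j(x,z)$ into $\C^N$, and complex vector fields $Z_j(x,s,z)$, for $(x,s,z)\in\Sigma_j\times[0,1]\times D$. They are to be smooth, holomorphic in $z$, and real when $z$ is real. With $B_r\subset\R^n$ the ball of radius $r$ about the origin, we assume:
\begin{enumerate}
\item[(A1)] $dY_j$ and $Z_j$ are bounded, and $\re[\bar z\,g(Y_j)]\ge c\,h_j$;
\item[(A2)] $\partial_sY_j=\omega z\,\cR(Y_j)+dY_j(Z_j)+o(1)$ and $X_j=Y_j|_{s=0}+o(1)$;
\item[(A3)] there are charts $B_4\to\Sigma_j$ in which $h_j$ and $h_j^{-1}$ are bounded, $Z_j=0$, and $\Gamma(Y_j)=\Gamma^\infty+o(1)$, where $\Gamma^\infty$ is real analytic on $B_4$ and independent of $j,s,z$.
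\end{enumerate}

\begin{prop}\label{transfer}
Under these assumptions, for large $j$ there is a smooth map $U_j:B_1\times D\to\C^N$, holomorphic in $z$, such that
\begin{enumerate}
\item $U_j=Y_j|_{s=1}+o(1)$;
\item for real $z$, $U_j(\cdot,z)$ is the restriction to $B_1$, at time $\theta=\omega z$, of the rescaled flow with bounded second fundamental form starting from $X_j(\cdot,z)$.
\end{enumerate}
The threshold for $j$ and the bounds in (1) depend only on $D,\omega,\Gamma^\infty$ and on the bounds and rates of convergence in the assumptions.
\end{prop}

\begin{proof}
Adding $X_j-Y_j|_{s=0}$ to $Y_j$, we may assume $X_j=Y_j|_{s=0}$.

\emph{Step 1: the De Turck flow.} Take $\eta_1\in C_c^\infty(B_4)$ equal to $1$ on $B_3$, and define a connection on $\Sigma_j$ by $\widehat\Gamma=\eta_1\Gamma^\infty+(1-\eta_1)\Gamma(Y_j)$. Consider
\begin{equation}\label{deturck}
\partial_sW=\omega z\Big(g^{kl}(W)\big(\partial_k\partial_lW-\widehat\Gamma^m_{kl}\partial_mW\big)+\tfrac12W\Big)+dW(Z_j)
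\end{equation}
with $W|_{s=0}=X_j$. If a complex symmetric matrix $S$ has $\re S\ge c$, then $|S^{-1}|\le1/c$ and $\re S^{-1}\ge c/|S|^2$. So (A1) gives $\re[z\,g^{-1}(Y_j)]\ge c\,h_j^{-1}$. Moreover, $Y_j$ solves (\ref{deturck}) up to $o(1)$, by (A2) and (A3). Lemma \ref{perturbation} therefore applies to $w=W-Y_j$. It gives a solution which is holomorphic in $z$, and $W=Y_j+o(1)$ by interpolation.

Equation (\ref{deturck}) can be written as $\partial_sW=\omega z\,\cR(W)+dW(P)$, where
$$P^m=Z_j^m+\omega z\,g^{kl}(W)\big(\Gamma_{kl}^m(W)-\widehat\Gamma_{kl}^m\big).$$
The field $P$ is bounded, and $P=o(1)$ on $B_3$. For real $z$, $W$ is real by uniqueness. If $\psi_s$ is the flow of $-P$, then $W(\psi_s(x),s)$ is the rescaled flow in (2) at time $\omega zs$. This flow is unique by \cite{CY}. It remains to make sense of $W(\psi_1(x),1)$ for complex $z$.

\emph{Step 2: complex translations.} Take $\eta_2\in C_c^\infty(B_3)$ equal to $1$ on $B_2$. For small $\xi\in\R^n$, the map $\kappa(x)=x+s\eta_2(x)\xi$ is a diffeomorphism of $\Sigma_j$. The composition $W^\xi=W\circ\kappa$ has initial value $X_j$, and it solves (\ref{deturck}) with $\widehat\Gamma$ and $Z_j$ replaced by
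$$\kappa^*\widehat\Gamma\qquad\text{and}\qquad Z_j+(d\kappa)^{-1}(\eta_2\xi).$$
Since $\widehat\Gamma=\Gamma^\infty$ is analytic on $B_3$, these coefficients extend holomorphically to small $\xi\in\C^n$. They differ from the original ones by $O(|\xi|)$ in each $C^k$ norm.

Apply lemma \ref{perturbation} with $\zeta=(z,\xi)$. There is $\xi_0>0$, independent of $j$, such that for large $j$ and $|\xi|<2\xi_0$ the new equation has a solution $W^\xi$, holomorphic in $(z,\xi)$, with $W^\xi-Y_j$ bounded. For real $\xi$ it equals $W\circ\kappa$, because
$$\|W\circ\kappa-Y_j\|_{2+\alpha}\le C|\xi|+o(1)\le r_1$$
if $\xi_0$ is small. On $B_2$ put
$$P^\xi(x,s)=\omega z\,g^{kl}(W^\xi)\big(\Gamma_{kl}(W^\xi)-\Gamma^\infty_{kl}(x+s\xi)\big).$$
This is bounded and holomorphic in $(z,\xi)$. For real $\xi$ it equals $P(x+s\xi,s)=o(1)$. By Vitali's theorem in the variable $\xi$, both $P^\xi$ and its $\xi$-derivatives are $o(1)$ for complex $|\xi|\le\xi_0$.

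\emph{Step 3: removing the gauge.} For $x\in B_1$ and $z\in D$, consider the equation
$$\xi(s)=-\int_0^1P^{\xi(ss')}(x,ss')\,ds'.$$
For large $j$, its right hand side is a contraction of the ball of radius $\xi_0$ in $C^0([0,1],\C^n)$. By the implicit function theorem, the fixed point is smooth in $x$ and holomorphic in $z$. It tends to zero uniformly together with each $x$-derivative. For real $z$ it is real, and $x+s\xi(s)$ is an integral curve of $-P$, so it equals $\psi_s(x)$. Thus
$$U_j(x,z)=W^{\xi(1)}(x,1)$$
satisfies (2). Cauchy's estimates in $\xi$ give $U_j=W|_{s=1}+o(1)$, which is (1).
\end{proof}

\section{Estimates for the ends of a shrinker}
In this section $X:\Sigma\to\R^N$ is a non-compact shrinker which is cylindrical at infinity, and $g=g(X)$. Put $f=|X|^2/4$ and $V=\nabla f$. Then
$$|V|\le\sqrt f,\qquad \nabla^2f=\tfrac12g-H\cdot A,\qquad \cR(X)=dX(V).$$
So the flow $\Phi_\sigma$ of $V$ is complete, and $G(\sigma)=X\circ\Phi_\sigma$ is the rescaled flow starting from $X$.

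Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For large $R$ set $\chi_R=\chi(\log f/\log R)$. Then $\chi_R=1$ on $\{f\le R\}$ and $\chi_R=0$ on $\{f\ge R^2\}$. Since $|\nabla^k\log f|\le C_kf^{-1/2}$ for $k\ge1$ and $f\ge1$, we have
\begin{equation}\label{cutoff}
|X|\,|\nabla^k\chi_R|\le\frac{C_k}{\log R},\qquad k\ge1.
\end{equation}

First we extend $G$ to small complex $\sigma$.

\begin{lem}\label{small disc}
There is $\delta>0$ such that $G$ extends holomorphically to $\Sigma\times\{|\sigma|<2\delta\}$. On this set, $G-e^{\sigma/2}X$ is bounded together with each spatial derivative, and $|g(G)-g|\le1/6$. Moreover, $G-\cC_X$ and all its derivatives tend to zero as $f\to\infty$, uniformly for $|\sigma|\le\delta$.
\end{lem}

\begin{proof}
Apply proposition \ref{transfer} with $\omega=1$, $h_j=j^2g$, $X_j=jX$, $Y_j=e^{sz/2}jX$ and $Z_j=0$. As chart use normal coordinates for $h_j$ about any point, with $\Gamma^\infty=0$. The assumptions hold uniformly in this point, so one large $j$ works for all points.

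Let $F(t)=\sqrt{-t}\,G(-\log(-t))$ be the MCF with $F(-1)=X$. The rescaled flow starting from $jX$ is
$$e^{\theta/2}jF\big(-1+j^{-2}(1-e^{-\theta})\big).$$
Hence $F(t)-X$ extends, with bounded derivatives, to a disc about some $t_1\in(-1,0)$. Equivalently, $G(\sigma)-e^{\sigma/2}X$ does so on a disc about some real $\sigma_1$. Now
$$G(\sigma)-e^{\sigma/2}X=\big[G(\sigma+\sigma_1)-e^{\sigma/2}G(\sigma_1)\big]\circ\Phi_{-\sigma_1},$$
and $\Phi_{\sigma_1}^*g=g(G(\sigma_1))$ is uniformly equivalent to $g$ with bounded derivatives. For small $\delta$, this proves all but the last assertion.

Let $x_j\to\infty$. Along a subsequence, $(X,x_j)$ converges to a cylinder $X'$, and $G(\sigma)-e^{\sigma/2}X(x_j)$ converges to a holomorphic family of maps. For real $\sigma\ge0$ the limit is a rescaled flow starting from $X'$ with bounded second fundamental form, so it equals $\cC_{X'}(\sigma)$ by \cite{CY}. The same then holds for complex $\sigma$, and the last assertion follows.
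\end{proof}

Far out on the ends, the extension goes much further.

\begin{prop}\label{ends}
For each $D$ there are $R>0$ and a convex neighbourhood $\mathcal N$ of $\widehat D$ such that $G$ extends holomorphically to $\{f>R\}\times\mathcal N$. Moreover, $G-\cC_X$ and all its derivatives tend to zero as $f\to\infty$, uniformly on $\mathcal N$.
\end{prop}

\begin{proof}
For $\lambda\in(0,1]$, let $(*)_\lambda$ be the assertion, for all $D$, with $\lambda\widehat D$ in place of $\widehat D$. By lemma \ref{small disc} it holds for $\lambda\le\delta/3$. It suffices to show that $(*)_\lambda$ implies $(*)_{\lambda+\omega}$ whenever $0<\omega\le\delta/3$ and $\lambda+\omega\le1$.

Fix $D$, and let $x_j\to\infty$ be points such that $(X,x_j)$ converges to a cylinder. Choose $R_j\to\infty$ with $f(x_j)\ge R_j^5$. On $(\Sigma_j,h_j)=(\Sigma,g)$ define $Z_j=0$ and
\begin{align*}
\sigma_j(x,s,z)&=\big((1-\chi_{R_j^2}(x))\lambda+s\omega\big)z,\\
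Y_j&=\chi_{R_j}\,G(x,\sigma_j)+(1-\chi_{R_j})\,\cC_X(x,\sigma_j),\\
X_j&=G(x,\sigma_j(x,0,z)).
\end{align*}
On $\{f\le R_j^2\}$ we have $\sigma_j=s\omega z$, so $|\sigma_j|<\delta$. Thus $Y_j$ is well defined by lemma \ref{small disc}. By $(*)_\lambda$, $X_j$ is well defined and $X_j=Y_j|_{s=0}+o(1)$.

We check the rest of (A1) and (A2). On $\{f\le R_j\}$, $Y_j=G(s\omega z)$ is an exact solution, and $\re[\bar z\,g(Y_j)]\ge(\frac13-\frac16)|z|\,g$. On $\{f\ge R_j\}$, lemma \ref{small disc} gives $Y_j=\cC_X(\sigma_j)+o(1)$. Let $q_j$ be any points of the latter set. On the unit ball about $q_j$, write
$$\cC_X(\sigma_j)=\cC_{X-X(q_j)}(\sigma_j)+e^{\sigma_j/2}X(q_j).$$
By (\ref{cutoff}), the differential of the last term is $o(1)$. That term also solves $\partial_sY=\omega zY/2$ exactly, so it contributes $o(1)$ to (A1) and (A2). Again by (\ref{cutoff}), the first term converges smoothly along a subsequence to
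$$\cC_{X'}\big((\lambda'+s\omega)z\big),$$
where $X'$ is a cylinder and $\lambda'\in[0,\lambda]$ is a constant. As the $q_j$ were arbitrary, lemma \ref{cylinder} gives (A1) and (A2). It also gives (A3), in charts centred at $x_j$ which converge to an analytic chart of the limit cylinder.

For real $z$ we have $X_j=X\circ\Psi$, where $\Psi(x)=\Phi_{\sigma_j(x,0,z)}(x)$. Since $X_j$ is an immersion, $\Psi$ is a local diffeomorphism, and the rescaled flow starting from $X_j$ is $G(\theta)\circ\Psi$. Near $x_j$ this equals $G(\lambda z+\theta)$. By proposition \ref{transfer}, the map $z\mapsto G((\lambda+\omega)z)$ extends near $x_j$ to $D$, and differs there from $\cC_X((\lambda+\omega)z)$ by $o(1)$.

Every divergent sequence has a subsequence of the kind considered. So, outside a compact subset of $\Sigma$, $G$ extends to $(\lambda+\omega)D$ with the stated decay. Finally, $(\lambda+\omega)\widehat D$ is a compact convex subset of $\{|\sigma|<\delta\}\cup(\lambda+\omega)D'$ for some larger $D'$. This proves $(*)_{\lambda+\omega}$.
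\end{proof}

We do not know whether $G$ extends this far on the compact part of $\Sigma$. The next lemma avoids the question by allowing a tangential motion there.

\begin{lem}\label{core}
For each $D$ there are maps $\widehat G(\theta):\Sigma\to\C^N$ and complex vector fields $Z(\theta)$ supported in a fixed compact set, holomorphic in $\theta$ near $\widehat D$ and real for real $\theta$, such that
\begin{enumerate}
\item $\widehat G(0)=X$ and $\partial_\theta\widehat G=\cR(\widehat G)+d\widehat G(Z)$;
\item $\re[\bar z\,g(\widehat G(sz))]\ge\frac14|z|\,g$ for $z\in\overline D$ and $s\in[0,1]$;
\item $\widehat G-\cC_X$ and all its derivatives tend to zero as $f\to\infty$, uniformly in $\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
For large $R$, put $\widehat G(x,\theta)=G(x,(1-\chi_R(x))\theta)$. This equals $X$ on $\{f\le R\}$ and is defined elsewhere by proposition \ref{ends}, which also gives (3).

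On $\{f\le R\}$, (2) follows from $\re z\ge|z|/3$. Now let $R\to\infty$. As in the previous proof, near any points of $\{f\ge R\}$ the tensor $g(\widehat G(sz))$ converges along a subsequence to $g(\cC_{X'}(\lambda'sz))$, for a cylinder $X'$ and some $\lambda'\in[0,1]$. So (2) holds for large $R$ by lemma \ref{cylinder}.

For real $\theta$, write $\widehat G=X\circ\Psi$ with $\Psi(x)=\Phi_{(1-\chi_R(x))\theta}(x)$, and let $v=dX(V)\circ\Psi$. Then
$$\cR(\widehat G)=v,\qquad\partial_\theta\widehat G=(1-\chi_R)v,\qquad d\widehat G(V)=(1-\theta\,d\chi_R(V))\,v.$$
Thus (1) holds for real $\theta$ with
$$Z=-\frac{\chi_RV}{1-\theta\,d\chi_R(V)}.$$
By (\ref{cutoff}) the denominator is close to $1$ for large $R$. So $Z$ is holomorphic, and (1) follows from the identity theorem.
\end{proof}

\section{Main estimates}
We now continue a closed flow around its singular time. In coordinates, $|\cdot|$ denotes the Hermitian norm of the components.

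\begin{thm}\label{continuation}
Let $F$ be an admissible flow and let $x_0$ be a regular point. For every sufficiently small coordinate ball $B$ about $x_0$, there is $r>0$ such that $F$ extends holomorphically to $B\times\cS_r$. The extension satisfies
\begin{equation}\label{sector bounds}
\lim_{\cS_r\ni t\to T}\ \sup_B|dF(t)-dF(T)|=0,\qquad|\partial^kdF|\le\frac{C}{|T-t|^{k/2}},\quad k=0,1,2.
\end{equation}
\end{thm}

\begin{proof}
Choose $B$ so that $\overline B$ consists of regular points. Choose $D$ containing the segment $\{\frac9{10}+\ii b:|b|\le2\pi/3\}$, which lies in $\Omega$. We claim that for small $\tau$ the map $z\mapsto F(\cdot,T-\tau e^{-z})$ extends to $D$ near each point of $\overline B$, and that for each $k$
\begin{equation}\label{claim}
\tau^{(k-1)/2}\sup_{\overline B\times D}\big|\partial^k\big(F(\cdot,T-\tau e^{-z})-F(\cdot,T-\tau)\big)\big|\to0\quad\text{as }\tau\to0.
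\end{equation}
In the variable $-\log(T-t)$, these extensions are defined on real translates of $D$, so they agree on overlaps. They cover $\cS_r$ for small $r$, and (\ref{claim}) implies (\ref{sector bounds}).

It suffices to prove the claim near $x_j$, along a subsequence of any given sequences $\tau_j\to0$ and $x_j\in\overline B$. Let $p_j^a$ and $X^a$ be as in definition \ref{admissible}, normalized as described after it. Every limit of $(F_j,x_j)$ is a plane, so $d_j(x_j,p_j^a)\to\infty$. As $\Sigma$ is connected, each $X^a$ is non-compact. Let $f^a,\widehat G^a,Z^a$ be the objects associated with $X^a$ in section 4.

If $R_j\to\infty$ slowly enough, we can identify the sets $\{f^a\le R_j^3\}$ with disjoint subsets of $\Sigma$, at $d_j$-distance from $x_j$ tending to infinity, on which
$$F_j=X^a+y_j^a+o(1)$$
for some $y_j^a\in\R^N$. On the $a$-th set define $Z_j=zZ^a(sz)$ and
$$Y_j=\chi_{R_j}\big(\widehat G^a(sz)+e^{sz/2}y_j^a\big)+(1-\chi_{R_j})\,\cC_{F_j}(sz).$$
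On the rest of $\Sigma$ put $Z_j=0$ and $Y_j=\cC_{F_j}(sz)$. Take $X_j=F_j$ and $\omega=1$.

On $\{f^a\le R_j\}$, (A1) and (A2) follow from lemma \ref{core}. Outside these sets every limit of $F_j$ is a cylinder, so $\cC_{F_j}$ is defined there for large $j$. By lemma \ref{core}(3), we have $Y_j=\cC_{F_j}(sz)+o(1)$ there, and $Z_j=0$. Passing to limits about arbitrary points and using lemma \ref{cylinder}, we obtain (A1) and (A2) on all of $\Sigma$.

In the chart $x\mapsto x_j+\sqrt{\tau_j}\,x$ we have $Y_j=e^{sz/2}F_j+o(1)$, and (A3) holds with $\Gamma^\infty=0$. The rescaled flow starting from $F_j$ is $e^{\theta/2}\tau_j^{-1/2}F(\cdot,T-\tau_je^{-\theta})$. So proposition \ref{transfer} gives the extension and (\ref{claim}).
\end{proof}

For the rest of this section, let $F,\widetilde F$ be admissible flows on $[0,T)$. Suppose that neighbourhoods of a regular point of each are identified with a coordinate ball $B$, and that
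\begin{equation}\label{same}
F(\cdot,T)=\widetilde F(\cdot,T)\quad\text{on }B.
\end{equation}
We shrink $B$ and $r$ so that theorem \ref{continuation} applies to both flows. Let $\beta=5\pi/12$. Since $g(T)$ is positive definite and $\cos\beta>0$, by (\ref{sector bounds}) we may also assume that on $B\times\cS_r$
\begin{equation}\label{parabolic}
|g^{-1}|+|\tilde g^{-1}|\le C,\qquad\re(e^{\ii\beta}g^{-1})\ge c.
\end{equation}
By the identity theorem, both flows satisfy (\ref{evolution}) on $B\times\cS_r$.

For $0<\epsilon<r/2$, consider the ray
$$t=T-\epsilon+se^{\ii\beta},\qquad0\le s<r/2,$$
and put $\rho=\epsilon+s$. On this ray $|\arg(T-t)|\le7\pi/12$ and $\rho\sin(\beta/2)\le|T-t|\le\rho$, so the ray lies in $\cS_r$. Following \cite[Section 6]{LM}, define
$$\cQ=\rho^{-1}|dF-d\widetilde F|^2+|\Gamma-\widetilde\Gamma|^2+|A-\widetilde A|^2.$$
Fix $\phi\in C_c^\infty(B)$ with $0\le\phi\le1$ and $\phi=1$ on a smaller concentric ball $B'$. For $p\ge2$, set
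$$E(s)=\rho\int_B\cQ\,\phi^{2p}\,dx.$$

\begin{lem}\label{energy}
There are constants $\Lambda\ge1$ and $C$, independent of $\epsilon$ and $p$, such that $\rho\cQ\le C$ and
$$E'\le\frac\Lambda\rho E+\Lambda p^2\int_B\rho\cQ\,\phi^{2p-2}\,dx.$$
\end{lem}

\begin{proof}
By (\ref{sector bounds}), both flows satisfy
$$|dF|\le C,\qquad|\Gamma|+|A|\le C\rho^{-1/2},\qquad|\nabla A|\le C\rho^{-1}.$$
In particular $\rho\cQ\le C$. Also $|g^{-1}-\tilde g^{-1}|\le C(\rho\cQ)^{1/2}$ by (\ref{parabolic}).

Write $u=A-\widetilde A$ and $q=(\cQ/\rho)^{1/2}$. In coordinates,
$$\nabla A=\partial A+\Gamma*A,\qquad\Delta A=\partial_k(g^{kl}\nabla_lA)+\Gamma*\nabla A.$$
Thus $|\nabla A-\widetilde\nabla\widetilde A-\partial u|\le Cq$. Subtracting the equations (\ref{evolution}) for the two flows gives
$$|\partial_t(dF-d\widetilde F)|+\rho^{1/2}|\partial_t(\Gamma-\widetilde\Gamma)|\le C(|\partial u|+q)$$
and
$$\partial_tu=\partial_k(g^{kl}\partial_lu+J^k)+I,\qquad|J|\le Cq,\quad|I|\le C\rho^{-1/2}(|\partial u|+q).$$
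Since $\partial_s=e^{\ii\beta}\partial_t$, the first estimate yields
$$\partial_s\big(\rho^{-1}|dF-d\widetilde F|^2+|\Gamma-\widetilde\Gamma|^2\big)\le Cq(|\partial u|+q).$$
For the remaining term we integrate by parts and use (\ref{parabolic}):
\begin{align*}
\frac d{ds}\int|u|^2\phi^{2p}
&=2\re\Big[e^{\ii\beta}\int\Big(I\cdot\bar u\,\phi^{2p}-(g^{kl}\partial_lu+J^k)\cdot\partial_k(\bar u\,\phi^{2p})\Big)\Big]\\
&\le\int\big(-2c|\partial u|^2+Cq(|\partial u|+q)\big)\phi^{2p}\\
&\quad+Cp\int(|\partial u|+q)\,\cQ^{1/2}\phi^{2p-1}.
\end{align*}
Add the two inequalities and absorb the terms containing $|\partial u|$ by Cauchy--Schwarz. This gives
$$\frac d{ds}\int\cQ\,\phi^{2p}\le\frac C\rho\int\cQ\,\phi^{2p}+Cp^2\int\cQ\,\phi^{2p-2},$$
and the lemma follows.
\end{proof}

\begin{prop}\label{decay}
For all small $s>0$,
$$\int_{B'}|dF-d\widetilde F|^2(x,T+se^{\ii\beta})\,dx\le Ce^{-c/s}.$$
\end{prop}

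\begin{proof}
Considering the cases $\phi^2\ge2\Lambda p\rho$ and $\phi^2<2\Lambda p\rho$ separately, we see that
$$\Lambda p^2\phi^{2p-2}\le\frac p{2\rho}\phi^{2p}+\Lambda p^2(2\Lambda p\rho)^{p-1}.$$
For $p\ge4\Lambda$, lemma \ref{energy} therefore gives
$$E'\le\frac{3p}{4\rho}E+C\Lambda p^2(2\Lambda p\rho)^{p-1}.$$
Multiplying by $\rho^{-3p/4}$ and integrating, we obtain
\begin{equation}\label{integrated}
E(s)\le(\rho/\epsilon)^{3p/4}E(0)+2C(2\Lambda p\rho)^p.
\end{equation}

The quantity $E(0)$ is evaluated at the real time $T-\epsilon$. For real times, both flows are smooth on $B$ up to $T$, and the equation expresses all time derivatives in terms of spatial ones. By (\ref{same}), $F-\widetilde F$ and its spatial derivatives vanish to infinite order at $T$. Hence $E(0)=O(\epsilon^m)$ for every $m$. Letting $\epsilon\to0$ in (\ref{integrated}) with $s$ and $p$ fixed gives
$$\int_{B'}|dF-d\widetilde F|^2(x,T+se^{\ii\beta})\,dx\le2C(2\Lambda ps)^p.$$
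Now take $p=(2e\Lambda s)^{-1}$.
\end{proof}

\begin{thm}\label{local}
If two admissible flows satisfy (\ref{same}) near a regular point of each, then $F=\widetilde F$ on $B'\times(T-r,T]$.
\end{thm}

\begin{proof}
Let $\varphi\in C_c^\infty(B')$, and let $\Theta(t)$ be a component of $\int(dF-d\widetilde F)\varphi\,dx$. This is a bounded holomorphic function on $\cS_r$. The map $\zeta=(T-t)^{6/7}$ takes the subsector $|\arg(T-t)|<7\pi/12$ onto a half disc in $\{\re\zeta>0\}$. It takes the ray $t=T+se^{\ii\beta}$ to the negative imaginary axis, where proposition \ref{decay} gives
$$\log|\Theta|\le C-c|\zeta|^{-7/6}.$$
So $\log|\Theta|$ is not integrable along the diameter near $\zeta=0$.

For a bounded holomorphic function which is not identically zero, the logarithm of the modulus of its boundary values is integrable with respect to harmonic measure \cite{Koosis}. Near $\zeta=0$ this measure is comparable to length. Hence $\Theta\equiv0$. Therefore $dF=d\widetilde F$, and so $H=\widetilde H$, on $B'\times(T-r,T)$. Integrating in time from $T$ gives $F=\widetilde F$.
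\end{proof}

\section{Proof of theorem \ref{thm surfaces} and theorem \ref{thm hypersurfaces}}
It remains to check that the flows in these theorems are admissible. Let $\lambda_1=\sqrt{2\pi/e}$ be the entropy of $S^1\times\R$. We use the following results.
\begin{enumerate}
\item[(a)] Every blow-up limit of a MCF of closed embedded surfaces in $\R^3$ has multiplicity one (Bamler and Kleiner \cite{BK}).
\item[(b)] There is $\delta_0>0$ such that the only properly embedded shrinkers in $\R^3$ with entropy below $\lambda_1+\delta_0$ are planes, the round sphere and round cylinders (Bernstein and Wang \cite{BW}).
\item[(c)] A smooth properly embedded ancient flow in $\R^3$ with entropy at most $\lambda_1$ is a plane, a round sphere, a round cylinder, a bowl or an ancient oval. In particular it is convex (Choi, Haslhofer and Hershkovits \cite{CHH}).
\item[(d)] In any dimension, all singular points near a cylindrical one are cylindrical. Every nonempty blow-up limit whose centres converge to a cylindrical point has multiplicity one and is planar or convex (Bamler and Lai \cite{BL}).
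\item[(e)] A convex ancient flow with $\limsup_{t\to-\infty}|t|\sup|A|^2<\infty$ is a plane or a shrinking $S^k\times\R^{n-k}$ (Lynch \cite{Lynch}).
\end{enumerate}

\begin{lem}\label{structure}
A flow as in theorem \ref{thm surfaces} or theorem \ref{thm hypersurfaces} is admissible, and the singular points of $M_T$ form an $\mathcal H^n$-null set.
\end{lem}

\begin{proof}
By (\ref{typeI}), all blow-up limits centred at time $T$ are smooth for $t<0$ and satisfy $|A|^2\le L/|t|$. Let $\mathcal P\subset M_T$ be the set of singular points which are not cylindrical. It is closed, by (d).

Let $y\in\mathcal P$ and $y_j\to y$, with $r_j=|y_j-y|>0$. Along a subsequence, the dilations by $r_j^{-1}$ about $(y,T)$ converge to a tangent flow $\mathcal T$, and $(y_j-y)/r_j$ converges to a unit vector $v$. Let $\vartheta$ be the Gaussian density of $\mathcal T$ at $(v,0)$.

In theorem \ref{thm hypersurfaces} the point $y$ is asymptotically conical, so $\vartheta\le1$. In theorem \ref{thm surfaces} we have $\vartheta\le\lambda_1$. Indeed, for $t<0$ a nonempty tangent flow of $\mathcal T$ at $(v,0)$ is self-similar and invariant under translations along $v$ \cite{Wh1}. It is also a blow-up limit of $M_t$, so it is smooth and embedded, and has multiplicity one by (a). By the classification of embedded shrinking curves \cite{AL}, it is a plane or a round cylinder.

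Given $\epsilon>0$, the Gaussian density ratio of $\mathcal T$ at $(v,0)$ is less than $\vartheta+\epsilon$ at some positive scale. For large $j$ the same is true of the dilated flows, at all centres close to $(v,0)$. By Huisken's monotonicity formula \cite{Huisken}, it is then true at all smaller scales. Therefore:
\begin{enumerate}
\item[(i)] the Gaussian densities at $(y_j,T)$ have upper limit at most $\vartheta$;
\item[(ii)] if $\tau_j/r_j^2\to0$, then every limit of the dilations by $\tau_j^{-1/2}$ about $(y_j,T)$ has entropy at most $\vartheta$.
\end{enumerate}
By (i), together with \cite{Wh3} if $\vartheta\le1$ and with (a), (b) otherwise, $y_j\notin\mathcal P$ for large $j$. Thus $\mathcal P$ is discrete, and hence finite. The cylindrical points have Hausdorff dimension at most $n-1$ \cite{Wh1}. This proves the second assertion.

Now let $\tau_j\to0$. Along a subsequence, for each $y\in\mathcal P$ the hypersurfaces $\tau_j^{-1/2}(M_{T-\tau_j}-y)$ converge smoothly with multiplicity one to a properly embedded solution of $H=-X^\perp/2$. The limit has finitely many components, because each has Gaussian area at least one. For each component of each limit, choose points $p_j^a$ whose images converge to a point of that component. Then (1) of definition \ref{admissible} holds.

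Suppose that $d_j(x_j,p_j^a)\to\infty$ for all $a$. We may assume that $y_j=F(x_j,T-\tau_j)$ converges to some $y\in M_T$. Consider a limit of the dilations by $\tau_j^{-1/2}$ about $(y_j,T)$. If $y$ is regular, the limit is a plane. If $y$ is cylindrical, it is planar or convex by (d). If $y\in\mathcal P$, the choice of the $p_j^a$ forces $|y_j-y|^2/\tau_j\to\infty$. Then (ii) applies, and the limit is a plane if $\vartheta\le1$ and is convex by (c) otherwise.

In every case (e) shows that the limit is a plane or a shrinking $S^k\times\R^{n-k}$. Since $|A|^2\le L/|t|$ for all $t<0$, the sphere does not vanish before time $0$. So its radius at time $-1$ is at least $\sqrt{2k}$. This is (2) of definition \ref{admissible}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm surfaces} and theorem \ref{thm hypersurfaces}]
Smooth solutions of graphical MCF are real analytic in the space variables \cite{Friedman}. So $M_t$ and $\widetilde M_t$ are analytic for $0<t<T$, and so are the regular parts of $M_T$ and $\widetilde M_T$.

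By lemma \ref{structure}, these regular parts meet in a set of positive measure. Let $y$ be a density point of this set. Near $y$, the two slices are analytic graphs over a common tangent plane, and they agree on a set of positive measure. Hence they coincide near $y$. Identifying the parameter domains there by $\widetilde F(\cdot,T)^{-1}\circ F(\cdot,T)$, we obtain (\ref{same}).

Both flows are admissible by lemma \ref{structure}. So theorem \ref{local} shows that $M_t$ and $\widetilde M_t$ share an open set for each $t\in(T-r,T)$. Being closed, connected, embedded and analytic, they are equal. Equality at earlier times follows from backward uniqueness for smooth flows with bounded second fundamental form \cite[Theorem 1.4]{LM}.
\end{proof}

\section{Backward uniqueness past singularities}
\begin{proof}[Proof of theorem \ref{thm weak}]
Let $0=t_0<t_1<\dots<t_m=T$ include the exceptional times of both flows. A point of the spacetime support at a positive time has Gaussian density at least one, so it is a limit of points of earlier slices. Hence, for $k\ge1$, $M_{t_k}$ is the union of the final slices of the finitely many components of the flow on $(t_{k-1},t_k)$. The same holds for $\widetilde M_{t_k}$.

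Suppose that $\mathcal H^2(M_{t_k}\cap\widetilde M_{t_k})>0$. Then the final slices of some component of each flow meet in a set of positive area. By theorem \ref{thm surfaces}, these two components are the same flow $N_t$ on $(t_{k-1},t_k)$. If $k=1$, both flows are connected and smooth on $[0,t_1)$, and so $M_0=\widetilde M_0$.

If $k>1$, let $t$ decrease to $t_{k-1}$. The area of $N_t$ does not decrease as we do so. By the monotonicity formula for the Brakke flow, the area of $N_t$ in any ball of radius $R$ is at most $CR^2$. So the area measures converge along a subsequence to a nonzero measure $\nu\le C\mathcal H^2$, which is supported in $M_{t_{k-1}}\cap\widetilde M_{t_{k-1}}$. This intersection therefore has positive area, and the theorem follows by downward induction on $k$.
\end{proof}

\begin{rem}
For a flow with finitely many singular times, the last paragraph also shows that every slice before extinction has positive area. Hence the hypothesis $M_T=\widetilde M_T$ of \cite[Conjecture 1]{DH} implies the area condition in theorem \ref{thm weak}. Outermost flows are determined by their initial surfaces, so for them the conclusion is $M_t=\widetilde M_t$ for all $t$.
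\end{rem}

\end{document}
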